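\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cond}[thm]{Conditions}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathbf A}
\newcommand{\X}{\mathcal X}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
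\newcommand{\fq}{\mathfrak q}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Nilp}{\mathrm{Nilp}_{\Z_p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Eff}{Eff}

\begin{document}
\title{Emerton--Gee stacks for general targets:\\ algebraic stacks with affine stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an algebraic stack $Y$ of finite presentation over $\Z_p$, we study the stack $\X_Y$ of continuous $(\varphi,\Gamma)$-equivariant maps to $Y$. When $Y=BG$ with $G$ flat and affine, this is the Emerton--Gee stack of $G$, which Min proved to be a formal algebraic stack. We prove that $\X_Y$ is a Noetherian formal algebraic stack for every $Y$ whose stabilisers in characteristic $p$ are affine. The target need not be flat, be a quotient stack or have separated diagonal, and $p$ is arbitrary.

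The hypothesis on stabilisers cannot be dropped: formal algebraicity fails for the classifying stack of a family of elliptic curves. We also show that, over a $p$-adic field other than $\Q_p$, the derived stack attached to a smooth target can be classical only if the special fibre of the target has a discrete underlying space.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$. Emerton and Gee \cite{EG22} proved that the \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $K$ form a Noetherian formal algebraic stack $\X_n$. In \cite{Min24}, Min attached a stack $\X_G$ to each flat affine group scheme $G$ of finite type over $\Z_p$. It is shown there that $\X_G$ is a formal algebraic stack locally of finite presentation, and that its derived version is classical when $G$ is reductive.

An $R$-point of $\X_G$ is an equivariant map $\Spec\A_R\to BG$, where $\A_R$ is the coefficient ring of $(\varphi,\Gamma)$-modules. In this paper we replace $BG$ by an algebraic stack $Y$. There are two reasons to do so. First, natural spaces over $\X_G$ arise in this way: the target $[X/G]$ classifies $G$-objects with an invariant section of the associated $X$-bundle. Second, \cite{Min24} suggests that the $(\varphi,\Gamma)$-action makes $\Spec \A_R$ behave like a proper curve over $R$. For an honest proper flat source, Hall and Rydh \cite[Theorem 1.2]{HR19} proved that the mapping stack is algebraic as soon as the target has affine stabilisers. We show that the analogy holds in this generality.

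\subsection{The Emerton--Gee stack for general targets}
Fix a topological generator $\gamma$ of $\Gamma\cong\Z_p$, and let $\Nilp$ be the category of $p$-nilpotent rings.

\begin{dfn}\label{def-main}
Let $Y$ be an algebraic stack of finite presentation over $\Z_p$. For $R\in\Nilp$, let $\W_Y(R)$ be the groupoid of maps $x:\Spec\A_R\to Y$ equipped with commuting isomorphisms $\varphi^*x\cong x$ and $\gamma^*x\cong x$.

Suppose that $Y_{\F_p}$ has affine stabilisers. We call $x$ \emph{continuous} if, for every map from $R$ to a field $\kappa$ and every coherent sheaf $\cG$ on $Y$, the action of $\gamma$ on $x_\kappa^*\cG$ extends to a continuous action of $\Gamma$. Let $\X_Y\subset\W_Y$ be the full subfunctor of continuous objects.
\end{dfn}

For Noetherian $R$, it is equivalent to ask that every $x^*\cG$ be a continuous $\Gamma$-module (Lemma \ref{basic}). The stack $\X_{BG}$ is the stack $\X_G$ of \cite{Min24} (Corollary \ref{BG}).

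\begin{thm}[Theorem \ref{main}]\label{intro-main}
Let $Y$ be an algebraic stack of finite presentation over $\Z_p$ such that $Y_{\F_p}$ has affine stabilisers. Then $\X_Y$ is a Noetherian formal algebraic stack, locally of finite presentation over $\Spf\Z_p$. In particular $\X_{Y,\red}$ is an algebraic stack of finite presentation over $\F_p$.
\end{thm}

As in \cite{Min24}, ``locally of finite presentation'' means limit preserving.

The earlier results known to us all concern classifying stacks. Besides $\GL_n$, these are the group $\mathrm{GSp}_4$ \cite{Lee23}, the $L$-groups of tame groups \cite{Lin23} (see also \cite{Lin26} for the geometry of the reduced stack), and flat affine groups \cite[Theorem 1.2]{Min24}. The last theorem does not assert quasi-compactness; a remark in \cite{Min24}, credited to Lin, indicates it for $p>3$. Theorem \ref{intro-main} contains that theorem and adds quasi-compactness for all $p$. It also covers all quotients of algebraic spaces of finite presentation by such groups, all $\mathbb G_m$-gerbes over such spaces, and stacks with non-separated diagonal.

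We now explain the proof. The method of \cite{Min24} is to map $\X_G$ to a product of stacks $\X_n$ using a faithful representation, and to apply Artin's criteria in a relative situation. A general $Y$ has no faithful vector bundle, so there is no such map. Nor can Artin's criteria be applied to $\X_Y$ itself, since its formal objects need not be effective. We therefore prove a version of the criteria for \emph{formal} algebraic stacks (Proposition \ref{criterion}). It replaces effectivity by the requirement that the locus where a formal object is effective be constructible.

To verify this requirement we use coherent sheaves on $Y$, through the Tannaka duality of \cite{HR19}. Effectivity turns out to be detected by a single coherent sheaf on which all stabilisers act faithfully. We flatten its pullback by blowing up the coefficient ring, and then appeal to \cite{EG22}. Limit preservation needs a different argument, because the rings involved are not Noetherian. We deduce it from the fact that $\varphi$ is contracting.

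One would like to remove the last hypothesis from Theorem \ref{intro-main}. This is not possible. Coherent sheaves do not see an abelian stabiliser, so in that case continuity has to be imposed in another way, but the following failure does not depend on how this is done.

\begin{thm}[Theorem \ref{counter}]
Let $Y$ be the classifying stack of an elliptic curve over a smooth affine $\Z_p$-curve $C$. Suppose that $C_{\F_p}$ is irreducible and carries both ordinary and supersingular fibres. Then no full subfunctor of $\W_Y$ which imposes the usual continuity condition on constant objects is a formal algebraic stack.
\end{thm}

We do not determine exactly which targets with non-affine stabilisers give formal algebraic stacks.

\subsection{Derived Emerton--Gee stack for general targets}
Our obstruction theory comes from a derived extension $\fX_Y$ of $\X_Y$, obtained by allowing animated coefficients in Definition \ref{def-main}. In view of \cite{Min23,Min24}, one may ask whether classicality also extends from groups to other targets. The answer is negative.

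\begin{thm}[Theorem \ref{classical}]
Let $K\neq\Q_p$. Let $Y$ be as in Theorem \ref{intro-main}, and suppose that it is a flat local complete intersection over $\Z_p$. If $\fX_Y$ is classical up to nilcompletion, then $|Y_{\F_p}|$ is finite and discrete.
\end{thm}

For instance, $\fX_{[X/G]}$ with $X$ smooth can be classical only if every orbit in $X_{\overline\F_p}$ is open. We define $\fX_Y$ by $(\varphi,\Gamma)$-actions, and neither use nor prove a comparison with Laurent $F$-crystals.

\section{Emerton--Gee stack for general targets}
We use the notation of \cite[Chapter 2]{EG22}. The group $\Gamma$ is the Galois group of the cyclotomic $\Z_p$-extension of $K$, the field of norms is $E=k_\infty((T))$, and $\A$ is its Cohen ring. The group $G_K$ acts faithfully and isometrically on $E^{\rm sep}$, and $H=\ker(G_K\to\Gamma)$ is $\Gal(E^{\rm sep}/E)$.

For $R\in\Nilp$ put $\A_R^+=(W(k_\infty)\otimes_{\Z_p}R)[[T]]$ and $\A_R=\A_R^+[1/T]$. The operators $\varphi,\gamma$ are $R$-linear and continuous, and $\varphi$ is finite free with basis $1,T,\dots,T^{p-1}$. For the $T$-adic norm there is a constant $C$ with $|\varphi(a)|\le C|a|^p$. If $pR=0$, then $\varphi(T)=T^p$ and $\A_R^+$ is stable under $\varphi$ and $\Gamma$. If $R$ is Noetherian, then $\A_R$ is Noetherian and faithfully flat over $R$, and its formation commutes with finite base change. A (faithfully) flat map of Noetherian rings $R\to R'$ induces a (faithfully) flat map $\A_R\to\A_{R'}$.

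A \emph{finite type ring} is a finitely generated $\Z/p^a$-algebra for some $a$. A \emph{formal algebraic stack} is an fppf stack receiving a smooth surjection, representable by algebraic spaces, from a formal algebraic space \cite{Eme}. Its underlying reduced stack is a closed algebraic substack through which all maps from reduced schemes factor. It is \emph{Noetherian} if it is locally Noetherian, quasi-compact and quasi-separated. We need the following input.

\begin{thm}[{\cite[Theorem 1.2.1, \S3.4, Theorem 5.1.22]{EG22}}]\label{EG}
The stack $\X_n$ is a formal algebraic stack whose diagonal is affine and of finite presentation, and $\X_{n,\red}$ is of finite type over $\F_p$. The Herr complex of a projective \'etale $(\varphi,\Gamma)$-module over a finite type ring is perfect of amplitude $[0,2]$, and commutes with base change to finite type rings.
\end{thm}

\subsection{Finitely generated \'etale $(\varphi,\Gamma)$-modules}
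In this subsection $R\in\Nilp$ is Noetherian. Let $\Coh^\varphi(R)$ be the category of finite $\A_R$-modules $M$ with an isomorphism $\varphi^*M\cong M$. Let $\Coh^{\varphi,\gamma}(R)$ be the category of such modules with a commuting semilinear action of $\gamma^{\Z}$. Since $\varphi$ is flat, these are abelian tensor categories with internal Hom. Each $m\in M$ is uniquely a sum $\sum_{i=0}^{p-1}T^i\varphi(m_i)$, and we put $\psi(m)=m_0$.

\begin{lem}\label{ideals}
An ideal $\fb\subset\A_R$ with $\varphi(\fb)\A_R=\fb$ is generated by $\fb\cap R$. In particular, the Fitting ideals of any $M\in\Coh^\varphi(R)$ are extended from $R$.
\end{lem}
\begin{proof}
We may assume $\fb\cap R=0$. Suppose $\fb\ne0$. Then $\fb[p]$ is a nonzero submodule of $(k_\infty\otimes R[p])((T))$. It is closed and stable under $\varphi$ and $\psi$. Choose $f\in\fb[p]$ with constant term $f_0\neq0$. Then $f_0=\lim\varphi^n\psi^n(f)$ lies in $\fb$. So $\fb\cap(k_\infty\otimes R[p])$ is a nonzero Frobenius-stable $k_\infty$-subspace. By Galois descent it contains a nonzero element of $R[p]$, a contradiction.
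\end{proof}

Suppose $pR=0$. A \emph{lattice} in $M$ is a finite $\A_R^+$-submodule $\fM$ with $\fM[1/T]=M$. There is a constant $c$ with $\varphi(T^n\fM)\subset T^{pn-c}\fM$ and $\psi(T^{pn}\fM)\subset T^{n-c}\fM$ for all $n\in\Z$. So for $k\gg0$ the lattices $\fM_\pm=T^{\pm k}\fM$ have the following properties.
\begin{itemize}
\item $\varphi$ preserves $\fM_+$ and is topologically nilpotent on it.
\item $\psi$ preserves $\fM_-$, and any lattice is carried into $\fM_-$ by all high powers of $\psi$.
\end{itemize}
Let $M^+$ be the set of elements with bounded $\varphi$-orbit. Since $m=\psi^n\varphi^n(m)$, we have $\fM_+\subset M^+\subset\fM_-$. So $M^+$ is a $\varphi$-stable lattice. It is $\gamma$-stable if $M\in\Coh^{\varphi,\gamma}(R)$.

\begin{dfn}
An object $M\in\Coh^{\varphi,\gamma}(R)$ killed by $p$ is \emph{continuous} if some $\gamma^{p^n}$ acts trivially on $\fM/T\fM$ for some $\gamma$-stable lattice $\fM$. A general $M$ is continuous if $M/pM$ is. The full subcategory of continuous objects is denoted $\Coh^{\varphi,\Gamma}(R)$.
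\end{dfn}

In the first case, enlarge $n$ so that $\gamma^{p^n}$ is also trivial on $\OO_E/T^2$. Then
\begin{equation}\label{small}
(\gamma^{p^{n+k}}-1)T^i\fM=(\gamma^{p^n}-1)^{p^k}T^i\fM\subset T^{i+p^k}\fM\qquad(i\in\Z,\ k\geq 0).
\end{equation}
So the condition is independent of $\fM$, and says exactly that the action extends continuously to $\Gamma$. For projective $M$ over any $R$, our definition is the usual one by \cite[Lemma D.28]{EG22}. We write $M_{R'}=M\otimes_{\A_R}\A_{R'}$.

\begin{lem}\label{cont}
\begin{enumerate}
\item Continuity is stable under subquotients, extensions, tensor products and base change. Over a field it is stable under duals and can be checked after a field extension.
\item Let $R$ be a domain with fraction field $\kappa$. If $M_\kappa$ is continuous, then so is $M/M[f^\infty]$ for some nonzero $f\in R$.
\item Let $\Phi$ be an $R$-linear half-exact functor from finite $R$-modules to $\Coh^{\varphi,\gamma}(R)$. If $\Phi(R/\fp)_{\kappa(\fp)}$ is continuous for every prime $\fp$, then all $\Phi(N)$ are continuous.
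\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $0\to M'\to M\to M''\to0$ be exact and killed by $p$. A stable lattice $\fM$ induces stable lattices $\fM',\fM''$, and $0\to\fM'/T\to\fM/T\to\fM''/T\to0$ is exact. This treats subquotients and extensions killed by $p$. It follows that a general $M$ is continuous if and only if it has a finite filtration with continuous graded pieces killed by $p$, which gives the general case. The other claims follow by applying the operation in question to stable lattices.

(2) Let $r$ be minimal with $\Fit_r(M)\ne0$. By Lemma \ref{ideals} this ideal contains a nonzero $f\in R$. Then $M[1/f]$ is projective over $\A_R[1/f]$, so $\bar M=M/M[f^\infty]$ embeds in some $\A_R^n$. The injection $\bar M\to\A_\kappa^n$ factors through $M_\kappa$. Hence $\fM=\bar M\cap M_\kappa^+$ is bounded in $\A^n_R$, and is a stable lattice in $\bar M$. Finally $\fM/T\fM$ embeds in $M_\kappa^+/TM_\kappa^+$.

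(3) By (1) and Noetherian induction, we may assume that $N=R/\fp$ and that the claim holds for its proper quotients. Put $M=\Phi(N)$ and choose $f\in R/\fp$ as in (2). For large $n$, the module $M$ embeds in $M/M[f^\infty]\oplus M/f^nM$, and $M/f^nM$ embeds in $\Phi(N/f^nN)$.
\end{proof}

The Herr complex $C(M)$ is the Koszul complex of the operators $\varphi-1$ and $\gamma-1$ on $M$. The next proof adapts the use of $\psi$ in \cite{Her98}.

\begin{prop}\label{herr}
For $M\in\Coh^{\varphi,\Gamma}(R)$, the cohomology groups of $C(M)$ are finite $R$-modules.
\end{prop}
\begin{proof}
By d\'evissage we may assume $pR=0$. Let $E'$ be the field of norms of $K(\mu_{p^\infty})/K$, and write the group of this extension as $\Gamma\times\Delta$ with $\Delta=\Gal(E'/E)$. Let $\epsilon\in E'$ be a compatible system of primitive $p$-power roots of unity. It is a $p$-basis of $E'$, and $g(\epsilon)=\epsilon^{\chi(g)}$ for the cyclotomic character $\chi$. The module $M'=M\otimes_EE'$ is continuous and is the topological direct sum $\bigoplus_{0\le i<p^n}\epsilon^i\varphi^n(M')$. The operator $\psi'(\sum_{i<p}\epsilon^i\varphi(m_i))=m_0$ commutes with $\Gamma\times\Delta$. So it preserves $M$, where it satisfies the same estimates as $\psi$.

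For large $n$, some $\gamma_n=\gamma^{p^j}$ has $\chi(\gamma_n)=1+p^nu$ with $u\in\Z_p^\times$. Then
\[
(\gamma_n-1)(\epsilon^i\varphi^n(m))=\epsilon^i\varphi^n\big((\epsilon^{iu}-1)m+\epsilon^{iu}(\gamma_n-1)m\big).
\]
If $p\nmid i$, then $\epsilon^{iu}-1$ has the same valuation as $\epsilon-1$, while the operator norm of $\gamma_n-1$ tends to zero by \eqref{small}. So for large $n$ the operator $\gamma_n-1$ has a continuous inverse on $M'^{\psi'=0}=\bigoplus_{p\nmid i}\epsilon^i\varphi^n(M')$. The same then holds for its divisor $\gamma-1$, and hence for $\gamma-1$ on $M^{\psi'=0}$.

Let $C'(M)$ be the Koszul complex of $1-\psi'$ and $\gamma-1$. The map $(\mathrm{id},\psi'):C(M)\to C'(M)$ has a continuous section in each degree. Its kernel is $\gamma-1:M^{\psi'=0}\to M^{\psi'=0}$, which is continuously contractible. So the map has a continuous $R$-linear homotopy inverse. Form $\fM_\pm$ from a $\gamma$-stable lattice, using $\psi'$. The three maps
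\[
C'(\fM_-)\to C'(M)\to C(M)\to C(M/\fM_+)
\]
are quasi-isomorphisms, as $1-\psi'$ is bijective on $M/\fM_-$ and $\varphi-1$ is bijective on $\fM_+$. The composite is continuous with discrete target. So in each degree it factors through a sum of copies of some $\fM_-/T^k\fM_-$, which is a finite $R$-module.
\end{proof}

\subsection{\'Etale $(\varphi,\Gamma)$-modules with $Y$-structure}
Until the end of Subsection \ref{sec-obs}, $Y$ is as in Theorem \ref{intro-main}.

\begin{thm}[{\cite[Theorem 1.1, Proposition 8.2]{HR19}}]\label{HR}
Let $Z$ be a Noetherian algebraic stack with affine stabilisers. For an excellent ring $A$, pullback identifies $Z(A)$ with the groupoid of right exact tensor functors $\Coh(Z)\to\Coh(A)$. Moreover $Z$ has a finite stratification by reduced locally closed substacks $[Q/\GL_n]$ with $Q$ quasi-affine.
\end{thm}

Adic completions of excellent rings are excellent \cite{KS21}. In particular $\A_R$ is excellent when $R$ is.

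Fix such a stratification of $Y_{\F_p}$, with strata $Y_i=[Q_i/\GL_{n_i}]$ and tautological bundles $\cE_i$. Extend each $\cE_i$ to a coherent sheaf on $Y_{\F_p}$, and let $\cF$ be the direct sum of the extensions. Then \emph{every stabiliser of $Y_{\F_p}$ acts faithfully on the fibre of $\cF$}.

\begin{lem}\label{basic}
Let $R$ be Noetherian and $x\in\W_Y(R)$.
\begin{enumerate}
\item The preimage under $x$ of a closed substack of $Y$ is $\Spec\A_{R/I}$ for an ideal $I\subset R$.
\item If $R$ is a field, the image of $x$ is a single point, lying in some $Y_i$. In this case $x$ is continuous if and only if $x^*\cE_i$ is, if and only if $x^*\cF$ is.
\item The object $x$ is continuous if and only if $x^*\cG$ is continuous for all $\cG\in\Coh(Y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) and the first claim of (2) follow from Lemma \ref{ideals}. Every coherent sheaf on $Y_i$ is a quotient of the bundle attached to a representation of $\GL_{n_i,\F_p}$. Every such representation is a subquotient of a sum of tensor products of copies of the standard representation and its dual. So the rest of (2) follows from Lemma \ref{cont}(1). For (3), apply Lemma \ref{cont}(3) to $\Phi(N)=x^*\cG\otimes_RN$.
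\end{proof}

Combining this with Theorem \ref{HR}, we get for each excellent $\Z/p^a$-algebra $R$
\begin{equation}\label{tannaka}
\X_Y(R)\simeq\{\text{right exact tensor functors }\Coh(Y_{\Z/p^a})\to\Coh^{\varphi,\Gamma}(R)\}.
\end{equation}

\subsection{Artin's criteria for formal algebraic stacks}
By an \emph{adic ring} we mean a Noetherian ring $B$, complete for an ideal $J$ such that $B/J$ is a finite type ring. A \emph{complete local ring} is an adic ring with $J$ maximal, so its residue field is finite. Let $\mathbf C$ be the $\infty$-category of animated rings $R$ such that $\pi_0R$ is a finite type ring and $\pi_*R$ is a finite $\pi_0R$-module.

Let $\X$ be a functor from $\Nilp$ to groupoids, and put $\widehat\X(B)=\varprojlim\X(B/J^n)$. For $\eta\in\widehat\X(B)$ and a maximal ideal $\fn\subset B$, let $\eta_\fn$ be the induced object over $\widehat B_\fn$. Let $S$ be a complete local ring and $\xi\in\widehat\X(S)$. We call $\xi$ \emph{versal} if $\Spf S\to\X$ has the lifting property for surjections of finite local rings. If $pS=0$, we call $\xi$ \emph{effective} if it comes from $\X(S)$. In general we put
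\[
\Eff(\xi)=\{\fp\in\Spec S/p:\ \xi_{S/\fp}\text{ is effective}\}.
\]

\begin{cond}\label{conds}
\begin{enumerate}
\item[(a)] $\X$ is a limit preserving fppf stack.
\item[(b)] The restriction of $\X$ to finite type rings extends to a functor $\fX$ from $\mathbf C$ to anima with two properties. It preserves $R_1\times_{R_0}R_2$ whenever $\pi_0R_1\to\pi_0R_0$ is surjective with nilpotent kernel and $\pi_0R_2\to\pi_0R_0$ is finite. For each finite type ring $R$ and $x\in\X(R)$, there is $\LL_x\in D^-_{\rm coh}(R)$ with
\[\Map(\LL_x,N)\simeq\mathrm{Fib}_x(\fX(R\oplus N)\to\fX(R)),\]
naturally in connective $N\in D^b_{\rm coh}(R)$.
\item[(c)] For each reduced complete local $\F_p$-algebra $S$, the functor $\X(S)\to\widehat\X(S)$ is fully faithful. If $S\to S_i$ are finitely many local maps of such rings and $S\to\prod S_i$ is injective, then $\xi\in\widehat\X(S)$ is effective as soon as all $\xi_{S_i}$ are.
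\item[(d)] For each adic ring $B$ and $\eta\in\widehat\X(B)$, there is a constructible subset of $\Spec B$ whose preimage in $\Spec\widehat B_\fn$ is $\Eff(\eta_\fn)$ for every maximal ideal $\fn$.
\end{enumerate}
\end{cond}

By (c), the formation of $\Eff(\xi)$ commutes with local maps of complete local rings. By (d) it is constructible, and it is clearly stable under specialisation, so it is closed.

\begin{prop}\label{criterion}
If $\X$ satisfies Conditions \ref{conds}, then it is a locally Noetherian formal algebraic stack, with an atlas $\coprod\Spf B$ by adic rings. Its diagonal is representable by algebraic spaces locally of finite presentation.
\end{prop}

We need two lemmas. The first adapts Lurie's construction of formal charts \cite[\S18.2.5]{Lur18}.

\begin{lem}\label{thicken}
Assume (b). Let $R$ be a finite type ring and $x\in\X(R)$. There are an adic ring $B$ with $B/J=R$ and a lift $\eta\in\widehat\X(B)$ of $x$ such that every $\eta_\fn$ is versal.

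Let $\fm\subset R$ be maximal with residue field $\kappa$. After inverting an element of $R\setminus\fm$, we can also arrange the following: if $t:B\to\kappa[\varepsilon]$ lifts $B\to\kappa$ and $t_*\eta$ is the trivial deformation of $x_\kappa$, then $t(J)=0$.
\end{lem}
\begin{proof}
As $\X$ is valued in groupoids, $\LL_x$ is $(-1)$-connective. So $\LL_{R/\fX}=\mathrm{cofib}(\LL_x\to\LL_{R/\Z_p})$ is connective. By (b) these complexes have transitivity triangles for finite ring maps, and maps $\LL_{R/\fX}\to N[1]$ classify square-zero extensions of the pair $(R,x)$ by a finite module $N$.

Choose a finite free $R$-module $F$ and a map $F\to\LL_{R/\fX}$ which is surjective on $\pi_0$. Starting from $(R_0,x_0)=(R,x)$, we construct thickenings $(R_n,x_n)$ and compatible maps $F\to\LL_n:=\LL_{R_n/\fX}\otimes^{\mathbb L}_{R_n}R$ whose cofibres $Q_n$ are $1$-connective.

Given stage $n$, put $N_n=\pi_1Q_n$. The map $\LL_{R_n/\fX}\to Q_n\to N_n[1]$ defines $(R_{n+1},x_{n+1})$. There is a triangle $\LL_{n+1}\to\LL_n\to D_n$, where $D_n=\LL_{R_n/R_{n+1}}\otimes^{\mathbb L}R$ satisfies $\tau_{\le1}D_n=N_n[1]$. Since $F$ is free, the given nullhomotopy of $F\to N_n[1]$ lifts to one of $F\to D_n$. We obtain a map $F\to\LL_{n+1}$ and a triangle $Q_{n+1}\to Q_n\to D_n$ whose second arrow is bijective on $\pi_1$. Hence $Q_{n+1}$ is $1$-connective and $\pi_1Q_{n+1}\to\pi_1Q_n$ is zero.

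Put $J_n=\ker(R_n\to R)$, so that $J_n^{n+1}=0$. We claim the following lifting property.
\begin{itemize}
\item[$(*)$] Let $R_n\to C$ be finite, and let $(C',c')$ be a square-zero extension of $(C,x_{n,C})$ by a finite module $N$ killed by $J_n$. Then $R_{n+1}\to C$ lifts to a map $(R_{n+1},x_{n+1})\to(C',c')$.
\end{itemize}
Indeed, the obstruction is a composite $\LL_{n+1}\to\LL_n\to N[1]$. The second map factors through $Q_n$ because $F$ is free, and $Q_{n+1}\to Q_n\to N[1]$ is zero because it is zero on $\pi_1$.

For $n\ge1$, the triangle $Q_n\to Q_0\to\LL_{R/R_n}$ gives $J_n/J_n^2\cong N_0=J_1$. Thus $R_n/J_n^2=R_1$. For $m\ge n$, repeated use of $(*)$ gives a map $R_n\to R_m/J_m^{n+1}$ lifting the identity of $R_1$. It is surjective, and its composite with $R_m/J_m^{n+1}\to R_n$ is a surjective endomorphism of a Noetherian ring. So both maps are bijective. Therefore $B=\varprojlim R_n$ is adic with $B/J^{n+1}=R_n$. Versality follows from $(*)$.

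For the last claim, localise so that $F\otimes\kappa\to\pi_0\LL_0\otimes\kappa$ can be chosen bijective. Then the injections $\Hom(\LL_0,\kappa)\to\Hom(\LL_n,\kappa)\to\Hom(F,\kappa)$ are bijective. The middle group classifies maps $t:R_n\to\kappa[\varepsilon]$ with a trivialisation of $t_*x_n$. So each such $t$ factors through $R$.
\end{proof}

The second lemma is a form of the algebraisation arguments in \cite{Art74,CdJ02}.

\begin{lem}\label{approx}
A $p$-nilpotent adic ring $B$ is a filtered colimit of finite type rings $R$, killed by the same power of $p$, with the following property. For each maximal ideal $\fn\subset B$, the map of completed local rings $\widehat R\to\widehat B_\fn$ is surjective, with kernel generated by a regular sequence $z$. Consequently, any section of this map gives an isomorphism $\widehat B_\fn[[z]]\cong\widehat R$.
\end{lem}
\begin{proof}
Write $B$ as a quotient of an adic completion $P$ of a polynomial ring $P_0$ over $\Z/p^a$. Choose an exact sequence $P^b\to P^c\to P\to B\to0$. The map $P_0\to P$ is regular. So by Popescu's theorem \cite[Tag 07GC]{Sta}, $P$ is a filtered colimit of smooth $P_0$-algebras $C$. For large $C$ the complex descends to $C^b\to C^c\to C$. Let $R$ be its cokernel.

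Complete at the points below $\fn$. The map $\widehat C\to\widehat P=\widehat P_0$ is a retraction of a formally smooth map, so $\widehat C=\widehat P[[z]]$ with $z$ generating the kernel. The Koszul homology $H_1(z;\widehat R)=\mathrm{Tor}_1^{\widehat C}(\widehat R,\widehat P)$ is a quotient of the middle homology of $\widehat P^b\to\widehat P^c\to\widehat P$, which vanishes. So $z$ is regular on $\widehat R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
By the usual induction, a versal object also has the lifting property for surjections of complete local rings.

\emph{Step 1: charts.} Let $\kappa$ be a finite field and $x_0\in\X(\kappa)$. We construct an adic ring $B$ and $\eta\in\widehat\X(B)$, with a $\kappa$-point above $x_0$, such that
\begin{equation}\label{good}
\eta_\fn\text{ is versal and }\Eff(\eta_\fn)\subset V(J\widehat B_\fn)\text{ for every maximal ideal }\fn.
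\end{equation}

Lemma \ref{thicken} for $(\kappa,x_0)$ gives a versal pair $(S,\xi)$. Write $\Eff(\xi)=V(I)$ with $I$ radical. By (c), $\xi$ is effective over $S/I$. By (a), the resulting object descends to some $x\in\X(R)$, where $R\to S/I$ is as in Lemma \ref{approx}. Let $\fm\subset R$ lie below the maximal ideal. The completion $\widehat R$ at $\fm$ is reduced, since its quotient $S/I$ by a regular sequence $z$ is reduced.

Versality lifts $S\to S/I$ to a map $S\to\widehat R$ carrying $\xi$ to the completion of $x$. The latter is effective and $\widehat R$ is reduced, so this map kills $I$. Hence $S[[z]]\to\widehat R$ is surjective with kernel $IS[[z]]$.

Apply Lemma \ref{thicken}, including its last claim, to $(R,x,\fm)$ to get $(B,\eta)$. Lift $S[[z]]\to\widehat R$ to $\alpha:S[[z]]\to\widehat B_\fm$ with $\alpha_*\xi\cong\eta_\fm$. Let $t:\widehat B_\fm\to\kappa[\varepsilon]$ be a tangent vector which is zero on $S[[z]]$. Then $t_*\eta$ is trivial, so $t$ factors through $\widehat R$, and therefore $t$ is zero. Thus $\alpha$ is surjective. It follows that $J\widehat B_\fm=I\widehat B_\fm$ and $\Eff(\eta_\fm)=V(J\widehat B_\fm)$.

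Let $\Omega\subset\Spec B$ be given by (d). No point of the constructible set $\Omega\setminus V(J)$ specialises to $\fm$. So it misses a neighbourhood $D(g)$ of $\fm$. Replacing $B$ by the completion of $B[1/g]$ gives \eqref{good}.

\emph{Step 2: the case of a representable diagonal.} Assume that the diagonal of $\X$ is representable by algebraic spaces. Take a map $\Spec C\to\X$ with $C$ of finite type. The fibre product $W=\Spf B\times_\X\Spec C$ is the colimit of the algebraic spaces $\Spec(B/J^n)\times_\X\Spec C$, which are locally of finite type. So \'etale locally $W=\Spf D$, where $D$ is an adic $C$-algebra with ideal of definition $JD$.

On each completed local ring of $D$, the object $\eta$ comes from $\X(C)$. Its effective locus is therefore the whole spectrum. By \eqref{good}, $J$ is nilpotent in each of these local rings, hence in $D$. So $W$ is an algebraic space locally of finite type, and it is smooth over $C$ by versality. As $x_0$ varies, the images of these spaces are open and contain all closed points of $\Spec C$. By (a), $\coprod\Spf B\to\X$ is a smooth atlas.

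Suppose in addition that $\X$ lives over a finite type ring, and that all formal objects over reduced complete local $\F_p$-algebras are effective. Then \eqref{good} forces $J$ to be nilpotent, so $\X$ is algebraic.

\emph{Step 3: the diagonal.} Let $x,x'\in\X(R)$ with $R$ of finite type. The functor $\Isom(x,x')$ is a fibre product, so it inherits (a) and (b). By the full faithfulness in (c), its formal objects over reduced complete local $\F_p$-algebras are uniquely effective. So it satisfies (c), (d) and the additional hypothesis of Step 2. The same holds for the equaliser of two of its sections over a finite type ring. Such an equaliser is a subfunctor of an affine scheme, so it has representable diagonal, and it is an algebraic space by Step 2. Thus $\Isom(x,x')$ has representable diagonal, and it too is an algebraic space by Step 2. Now Step 2 applies to $\X$.
\end{proof}

\subsection{Limit preservation}
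The first lemma is a variant of \cite[Theorems 1.1 and 1.2]{AHHR}.

\begin{lem}\label{chart}
Let $Z$ be an algebraic stack with affine stabilisers, of finite presentation over a finite type ring. Every map from an affine scheme to $Z$ factors through a smooth map $U\to Z$ with $U$ affine. The same holds after any extension of the base ring, and hence for every algebraic space of finite presentation over a $p$-nilpotent ring.
\end{lem}
\begin{proof}
We may assume that the map is $x:\Spec R\to Z$ with $R$ of finite type. Viewed as a derived Artin stack, $Z$ satisfies (b) \cite[Chapter 1, \S7]{GR17}. Lemma \ref{thicken} gives $(B,\eta)$ with $B$ $p$-nilpotent, and $\eta$ comes from $Z(B)$ by Theorem \ref{HR}. Descend it to $Z(R')$, with $R'\to B$ as in Lemma \ref{approx}.

For each maximal ideal $\fn\subset B$, versality provides a section of $\widehat R'\to\widehat B_\fn$ over $Z$. So $\widehat R'\cong\widehat B_\fn[[z]]$ is versal, and $\Spec R'\to Z$ is smooth at the image of $\fn$. Let $f_1,\dots,f_k\in R'$ cut out the non-smooth locus. They generate the unit ideal of $B$, so we can take $U=\Spec R'[g_1,\dots,g_k]/(\sum f_ig_i-1)$.
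\end{proof}

Fix $R\in\Nilp$. Put $A=\A_R$ and $A^0=\bigcup\A_{R_0}$, where $R_0$ runs over the finite type subrings of $R$. Then $A^0$ is dense in $A$.

\begin{lem}\label{newton}
Let $U,V$ be affine schemes of finite presentation over $A$. Let $(s,z):V\to\varphi^*U\times\mathbb A^N$ be smooth and let $t:V\to U$ be any map. Put $\mathrm{Fix}=\{v\in V(A):s(v)=\varphi^*t(v)\}$.
\begin{enumerate}
\item The set $z(\mathrm{Fix})$ is open in $A^N$.
\item Suppose that the data are defined over $A^0$, with $(s,z)$ \'etale there. If $v\in\mathrm{Fix}$ and $z(v)\in(A^0)^N$, then $v\in V(A^0)$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Tag 07CH]{Sta}, there is a smooth affine $V'\to V$ with a section such that $V'$ is \'etale over $\varphi^*U\times\mathbb A^{N+N'}$. So in (1) we may also assume that $(s,z)$ is \'etale. Embed $U$ in an affine space and write
\[
V=\{(y,z,w)\in\varphi^*U\times\mathbb A^N\times\mathbb A^m:f(y,z,w)=0\},
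\]
where $f$ is an $m$-tuple of polynomials with $\partial f/\partial w$ invertible on $V$. Lift $t$ to a polynomial map.

Let $v=(y_0,z_0,w_0)\in\mathrm{Fix}$. Choose a matrix $Q$ over $A^0$ close to $(\partial f/\partial w)(v)^{-1}$. For all $(y,z)$ near $(y_0,z_0)$ in the ambient affine space, $w\mapsto w-Qf(y,z,w)$ is a contraction of a small ball around $w_0$. Its fixed point $\omega(y,z)$ solves $f=0$ and is a Lipschitz function of $(y,z)$. Since $|\varphi(a)|\le C|a|^p$, the map
\[
y\longmapsto\varphi\big(t(y,z,\omega(y,z))\big)
\]
is a contraction of a small ball around $y_0$, for every $z$ near $z_0$. It preserves the closed subset $\varphi^*U(A)$, which contains $y_0$. So its fixed point lies in $\varphi^*U(A)$. This proves (1).

For (2), choose $R_0$ so that $f,t,Q,z_0$ are defined over $\A_{R_0}$ and both balls contain points over $\A_{R_0}$. Both iterations can be run in the closed $\varphi$-stable subring $\A_{R_0}$. So $y_0$ and $w_0$ have coordinates in $\A_{R_0}$.
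\end{proof}

\begin{prop}\label{prop-a}
$\X_Y$ satisfies condition (a).
\end{prop}
\begin{proof}
Let $Z$ be $Y_{A^0}$, or an algebraic space of finite presentation over $A^0$, equipped with an isomorphism $\varphi^*Z\cong Z$. We claim that every $\varphi$-equivariant object $x\in Z(A)$ comes from a $\varphi$-equivariant object of $Z(A^0)$.

By Lemma \ref{chart}, $x$ lifts to $u\in U(A)$ for a smooth map $U\to Z$ with $U$ affine. The $\varphi$-structure of $x$ gives an $A$-point of $\varphi^*U\times_ZU$ above $(\varphi^*u,u)$. Lift it to $v\in V(A)$, with $V$ affine and $(s,t):V\to\varphi^*U\times_ZU$ smooth. As in the previous proof, we may assume that $s$ extends to an \'etale map $(s,z):V\to\varphi^*U\times\mathbb A^N$. All these schemes and maps are defined over $A^0$. Each solution of $s(v')=\varphi^*t(v')$ defines a $\varphi$-equivariant object of $Z$.

Now pull back along $x$. We get algebraic spaces $U_x,V_x$ over $A$ and maps $s:V_x\to\varphi^*(U_x)$ and $t:V_x\to U_x$. A solution of $s(v')=\varphi^*t(v')$ in $V_x(A)$ is a solution in $V(A)$ together with an equivariant isomorphism between its object and $x$. In particular $v$ gives one.

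Use Lemma \ref{chart} to lift $u$ to a point $u_1$ of an affine scheme $U_1$ smooth over $U_x$. Use it again to lift $(v,\varphi^*u_1,u_1)$ to an affine scheme $V_1$ smooth over $V_x\times_{\varphi^*U_x\times U_x}(\varphi^*U_1\times U_1)$. The map $V_1\to\varphi^*U_1\times\mathbb A^N$ is smooth. By Lemma \ref{newton}(1) and density, there is a solution $v'\in V_x(A)$ with $z(v')\in(A^0)^N$. By Lemma \ref{newton}(2), its image in $V(A)$ lies in $V(A^0)$. This proves the claim.

Apply the claim to $Y_{A^0}$, to the $\Isom$ space of two equivariant objects, and to the equaliser of two equivariant isomorphisms. We find that $\varphi$-equivariant objects of $Y(A^0)$ and of $Y(A)$ form equivalent groupoids. Taking $\gamma$-fixed points gives $\W_Y(R)=\varinjlim\W_Y(R_0)$. So $\W_Y$ is limit preserving.

Let $x\in\W_Y(R_0)$ with $R_0$ of finite type, and let $\Omega\subset\Spec R_0$ be the set of points at which $x$ is continuous. By Lemma \ref{basic}(2) and Lemma \ref{cont}(2) for $x^*\cF$, if $\fp\in\Omega$ then $\Omega$ contains a dense open subset of $V(\fp)$. So $\Omega$ is open in the constructible topology. Let $R=\varinjlim R_i$ be a filtered colimit of $R_0$-algebras. If $\Spec R$ maps into $\Omega$, then so does some $\Spec R_i$, by compactness. Hence $\X_Y$ is limit preserving.

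It remains to check descent. The functor $\X_Y$ preserves finite products, so by limit preservation it suffices to treat a faithfully flat map $R\to R'$ of finite type rings. Almost perfect complexes over $\A_R$ satisfy descent along $\A_R\to\A_{R'\otimes_R\cdots\otimes_RR'}$ by \cite[Theorem 5.8]{Mat22}. These maps are faithfully flat, so finite modules satisfy descent too. By Theorem \ref{HR}, so does $\W_Y$. Continuity is fppf local by Lemma \ref{cont}(1).
\end{proof}

\begin{cor}\label{BG}
If $G$ is a flat affine group scheme of finite type over $\Z_p$, then $\X_{BG}$ is the stack $\X_G$ of \cite{Min24}. In particular $\X_{B\GL_n}=\X_n$.
\end{cor}
\begin{proof}
A $G$-torsor is the same as an exact tensor functor from $\Rep(G)$ to vector bundles \cite{Bro13}. So $\X_G\subset\W_{BG}$ is defined by continuity of the modules attached to finite free representations. Every coherent sheaf on $BG$ is a quotient of such a representation, so $\X_G\subset\X_{BG}$. Conversely, an object of $\X_{BG}$ descends to a finite type ring, where Lemma \ref{basic}(3) applies.
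\end{proof}

\subsection{Effectivity of formal objects}
We use a filtration of $G_K$ which plays the role of the ramification filtration. The relation between height and ramification goes back to Fontaine \cite{Fon85}, as does the lattice $D(V)$ below \cite{Fon90}. Effectivity for projective modules of bounded height is studied in \cite{EG21}.

Let $\OO$ be the valuation ring of $E^{\rm sep}$. For $m\ge1$, let $\tau_m:E^{\rm sep}\to E^{\rm sep}[[z]]$ be the unique homomorphism which is the identity modulo $z$ and sends $f(T)\in E$ to $f(T+T^mz)$. It maps each finite extension $F$ of $E$ into $F[[z]]$. Define
\[
E_m=\tau_m^{-1}\big(\OO[[z]][1/T]\big),\qquad
G_{K,m}=\{g\in G_K:\ gx\equiv x\bmod T^m\OO\text{ for all }x\in\OO\cap E_m\}.
\]
The $E_m$ are increasing Galois extensions of $E$, and the $G_{K,m}$ are decreasing closed subgroups. We call an action of $G_K$ \emph{bounded} if some $G_{K,m}$ acts trivially.

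\begin{lem}\label{ram}
\begin{enumerate}
\item If $F\subset E_m$ is finite over $E$, then $T^m$ lies in the different of $F/E$.
\item Let $h\ge1$, and let $P\in\GL_n(E)$ be such that $P$ and $T^hP^{-1}$ are integral. Any row vector $X$ over $E^{\rm sep}$ with $\varphi(X)=XP$ has entries in $\OO\cap E_{2h}$. It is zero if its entries lie in $T^{h+1}\OO$.
\item We have $\bigcap_mG_{K,m}=1$, and each $G_{K,m}$ has open image in $\Gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The elements of $\tau_m(\OO_F)$ lie in $\OO_F[[z]][1/T]$ and are integral over the normal ring $\OO_F[[z]]$. So they lie in $\OO_F[[z]]$. Taking the coefficient of $z$ shows that $T^m\,d/dT$ preserves $\OO_F$. If $\pi$ is a uniformiser of $F$, the different is generated by $dT/d\pi$, which therefore divides $T^m$.

(2) The equation gives $v(X)\le pv(X)\le v(X)+h$ for the $T$-adic valuation. This proves integrality and the last claim. Put $\tau=\tau_{2h}$ and $X'=\tau(X)-X$. Then $X'$ has no constant term, and
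\[
X'=\big(\varphi(X')+X(P-\tau(P))\big)\tau(P)^{-1},
\]
where $\varphi$ raises entries to the $p$-th power. Here $P-\tau(P)$ is divisible by $T^{2h}$ and $T^h\tau(P)^{-1}$ is integral. By induction on the degree in $z$, all coefficients of $X'$ lie in $T^h\OO$.

(3) Applying (2) to an $\OO_E$-basis of $\OO_F$ shows that $\bigcup E_m=E^{\rm sep}$. This gives the first claim. Let $g\in\Gamma$ be trivial on $\OO_E/T^{2m}$, so that $g(T)=T+T^mz_0$ with $z_0\in T^m\OO_E$. Then $x\mapsto\tau_m(x)(z_0)$ extends $g$ to $E_m$. By the proof of (1), it is the identity modulo $T^m$ on $\OO\cap E_m$. Any further extension to $E^{\rm sep}$ is an element of $G_{K,m}$ above $g$.
\end{proof}

Let $(S,\fm)$ be a complete local $\F_p$-algebra. Fontaine's equivalence \cite{Fon90} identifies $\varprojlim\Coh^\varphi(S/\fm^n)$ and $\varprojlim\Coh^{\varphi,\Gamma}(S/\fm^n)$ with the tensor categories $\Rep_S(H)$ and $\Rep_S(G_K)$ of continuous representations on finite $S$-modules.

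\begin{lem}\label{modules}
The completion functors $\Coh^\varphi(S)\to\Rep_S(H)$ and $\Coh^{\varphi,\Gamma}(S)\to\Rep_S(G_K)$ are exact and fully faithful. The essential image of the second consists of the bounded representations.
\end{lem}
\begin{proof}
Write $M_n=M/\fm^nM$ and $\widehat M=\varprojlim M_n$. Exactness is clear. The kernel $N$ of $M\to\widehat M$ lies in $\Coh^\varphi(S)$ and satisfies $\fm N=N$. By Lemma \ref{ideals}, $\Fit_0(N)$ is the unit ideal, so $N=0$.

Let $u\in\widehat M$ be fixed by $\varphi$. Then it is fixed by $\psi$, so its image in each $M_n$ comes from $\fM_-$. Since $\fM_-$ is compact for the $(\fm,T)$-adic topology, $u\in\fM_-$. Applying this to internal Homs proves full faithfulness for $\varphi$-modules. Compatibility with $\gamma$ can be checked in $\widehat M$.

\emph{Objects in the image are bounded.} Let $M\in\Coh^{\varphi,\Gamma}(S)$ and $\fM=M^+$. Choose $h\geq1$ with $T^h\fM\subset\A_S^+\varphi(\fM)$. The image $\fM_n\subset M_n$ is finite free over $\OO_E$, and the matrix of $\varphi$ on it is as in Lemma \ref{ram}(2). The $\F_p$-dual of the representation attached to $M_n$ is $\Hom_{E,\varphi}(M_n,E^{\rm sep})$, and each of its elements $f$ maps $\fM_n$ into $\OO\cap E_{2h}$.

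By Lemma \ref{ram}(3) and compactness, there is $m\ge2h$ such that $G_{K,m}$ acts trivially on $\fM/T^{h+1}\fM$. For $g\in G_{K,m}$ and $u\in\fM_n$, we get $g(f(g^{-1}u))\equiv f(u)$ modulo $T^{h+1}$. So $gf=f$ by Lemma \ref{ram}(2). The integer $m$ does not depend on $n$.

\emph{Bounded objects are in the image.} For $V\in\Rep_S(G_K)$ put
\[
D(V)=\varprojlim_n(V/\fm^nV\otimes_{\F_p}\OO)^H.
\]
This is a compact $\A_S^+$-module with actions of $\varphi$ and $\Gamma$, and $D$ is left exact. We show that $D(V)$ is finitely generated, by induction on the dimension of the support of $V$. This is clear if $V$ is finite. Otherwise, left exactness lets us divide by the $\fm$-power torsion and choose $s\in\fm$ which is a nonzerodivisor on $V$. Then $D(V)/sD(V)\subset D(V/sV)$ is finitely generated, and the topological Nakayama lemma applies.

Now restrict to representations trivial on $G_{K,m}$. On a finite such representation, $H$ acts through $\Gal(F/E)$ for some finite Galois $F\subset E_m$. Lemma \ref{ram}(1) has two consequences.

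First, some $\theta\in\OO_F$ has trace $T^m$. Averaging against $\theta$ shows that, for a surjection $V\to V'$ of finite representations, the cokernel of $D(V)\to D(V')$ is killed by $T^m$. By compactness the same holds without finiteness. So $M(V)=D(V)[1/T]$ is exact in $V$, and $M(V)/\fm^nM(V)=M(V/\fm^nV)$ is the module attached to $V/\fm^nV$ by Fontaine.

Second, let $e_j$ be an $\OO_E$-basis of $\OO_F$, with dual basis $e_j^*\in T^{-m}\OO_F$ for the trace form. The $p$-th powers of these bases are again dual. Hence $T^{pm}\OO_F\subset\sum\OO_Ee_j^p\subset\bigoplus_{i<p}T^i\OO_F^p$. So each element of $T^{pm}D(V)$ is uniquely $\sum_{i<p}T^i\varphi(u_i)$ with $u_i\in D(V)$. Thus $M(V)$ is \'etale.

Finally, $G_{K,m}$ acts trivially on $D(V)/T^mD(V)$ and has open image in $\Gamma$. So $M(V)$ is continuous.
\end{proof}

By \eqref{tannaka}, an object $\xi\in\widehat\X_Y(S)$ is a right exact tensor functor $\Coh(Y_{\F_p})\to\Rep_S(G_K)$. We write $\xi(\cG)$ for its values.

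\begin{prop}\label{prop-c}
Let $S$ be reduced. Then $\xi$ is effective if and only if $\xi(\cF)\otimes_S\kappa(\fp)$ is bounded for each minimal prime $\fp$. Moreover, $\X_Y$ satisfies condition (c).
\end{prop}
\begin{proof}
By \eqref{tannaka} and Lemma \ref{modules}, $\X_Y(S)\to\widehat\X_Y(S)$ is fully faithful, and $\xi$ is effective exactly when all $\xi(\cG)$ are bounded. This gives one implication.

For the other, Theorem \ref{HR} shows that $\xi$ is given by a point $y\in Y(S)$ and a homomorphism $\rho:G_K\to\Aut(y)$. The kernel of $\rho$ is closed, being the intersection of the kernels of the $\xi(\cG)$. Let $\Sigma\subset\Aut(y)$ be the subgroup of automorphisms which are trivial at all generic points of $\Spec S$.

We claim that $\Sigma$ is finite. The automorphism space of $y$ is of finite presentation over $S$, so it has an \'etale cover by an affine scheme $W$. Each element of $\Sigma$ lifts to $W(S^{\rm sh})$. As $S^{\rm sh}$ is reduced, the lift is determined by its values at the finitely many generic points. These values lie in the fibres of $W$ over the identity, which are finite. This proves the claim.

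Stabilisers act faithfully on the fibres of $\cF$. So the hypothesis gives $\rho(G_{K,m})\subset\Sigma$ for some $m$. Then $G_{K,m}\cap\ker\rho$ is open in $G_{K,m}$, and contains some $G_{K,m'}$ by Lemma \ref{ram}(3). Thus all $\xi(\cG)$ are bounded.

If $S\to\prod S_i$ is injective, each minimal prime of $S$ lies below a prime of some $S_i$. So the second half of (c) follows from the criterion just proved.
\end{proof}

\begin{prop}\label{prop-d}
$\X_Y$ satisfies condition (d).
\end{prop}
\begin{proof}
By Noetherian induction we may assume that $B$ is a domain of characteristic $p$ and that the claim holds for its proper quotients. Put $\widehat\A_B=\varprojlim\A_{B/J^n}$. Pulling back $\cF$ along $\eta$ gives a finite $\widehat\A_B$-module $M$. By Lemma \ref{ideals} for the rings $B/J^n$, its Fitting ideals are extended from $B$. Let $r$ be minimal with $\Fit_r(M)=\fa\widehat\A_B\neq0$. It suffices to find the constructible set over the complement of $V(\fa)$.

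We flatten $M$ as in \cite{RG71}. Let $\pi:X\to\Spec B$ be the blow-up of $\fa$. Take an affine open of $X$ on which $\fa$ is generated by a nonzerodivisor $f$, and let $B'$ be the $J$-adic completion of its ring. By flatness, $f$ is a nonzerodivisor in $\widehat\A_{B'}$. The module $M\otimes\widehat\A_{B'}$ has $\Fit_{r-1}=0$ and $\Fit_r=(f)$. So its quotient $M'$ by the elements killed by $f$ is projective of rank $r$ \cite[Tag 0F7M]{Sta}.

The $M'/J^nM'$ are continuous \'etale $(\varphi,\Gamma)$-modules, and they are compatible with restriction to smaller affine opens. They define a map from the $J$-adic completion of $X$ to $\X_r$. The preimage of $\X_{r,\red}$ is a closed formal subscheme. By Grothendieck's existence theorem, it is the completion of a closed subscheme $X'\subset X$. We claim that $\pi(X')\setminus V(\fa)$ is the required set.

Let $\fq\subset\widehat B_\fn$ be a prime not containing $\fa$. It lifts uniquely to $X\times_B\widehat B_\fn$. Complete the closure of this lift at a closed point and divide by a minimal prime. We get a complete local domain $S$, an injective local map $\widehat B_\fn/\fq\to S$, and a map $\Spec S\to X$ whose generic point lies over $\fq\cap B$.

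Pulling back $M'$ gives an object $\xi'\in\widehat\X_r(S)$, that is, a representation $V'$ on a free $S$-module. It is a quotient of $\eta_S(\cF)$ by a submodule killed by $f$. By Proposition \ref{prop-c}, applied to $Y$ and to $B\GL_r$,
\[
\fq\in\Eff(\eta_\fn)\iff V'\text{ is bounded}\iff\xi'\text{ is effective}.
\]
If $\xi'$ is effective, it factors through $\X_{r,\red}$ because $S$ is reduced. The converse holds because $\X_{r,\red}$ is algebraic. Finally, $\xi'$ factors through $\X_{r,\red}$ if and only if $\Spec S\to X$ factors through $X'$, that is, if and only if $\fq\cap B\in\pi(X')$.
\end{proof}

\subsection{Obstruction theory}\label{sec-obs}
The ring $\A$ is finite free over the corresponding ring for $\Q_p$, which is the $p$-completion of $\Z_p((T_0))$ for a $(\varphi,\Gamma)$-stable subring $\Z_p[[T_0]]$. For a $p$-nilpotent animated ring $R$, put
\[
\A_R=\A\otimes^{\mathbb L}_{\Z_p[[T_0]]}\big(\Z_p[[T_0]]\otimes^{\mathbb L}_{\Z_p}R\big)^\wedge_{(p,T_0)}.
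\]
This has commuting actions of $\varphi$ and $\gamma$, and agrees with the earlier definition for discrete $R$.

\begin{dfn}
View $Y$ as a derived Artin stack. Let $\fX_Y(R)$ be the union of those components of the homotopy fixed points $Y(\A_R)^{\varphi=1,\gamma=1}$ which lie over $\X_Y(\pi_0R)$.
\end{dfn}

The idea of using the $(\varphi,\Gamma)$-action on a cotangent complex is taken from \cite[\S2.4]{Min24}.

\begin{prop}\label{prop-b}
With the extension $\fX_Y$, the functor $\X_Y$ satisfies condition (b).
\end{prop}
\begin{proof}
The functor $R\mapsto\A_R$ preserves the fibre products in (b), and $Y$ preserves the resulting ones \cite[Chapter 1, Proposition 7.2.2]{GR17}. Continuity depends only on field-valued points. So $\fX_Y$ has the first property in (b).

Let $x\in\X_Y(R)$ with $R$ of finite type. The fibre of $\fX_Y(R\oplus N)\to\fX_Y(R)$ at $x$ is the anima underlying
\begin{equation}\label{tangent}
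\mathbb T(N)=\RHom_{\A_R}(x^*\LL_{Y/\Z_p},\A_R\otimes_RN)^{\varphi=1,\gamma=1},
\end{equation}
where the fixed points are derived. For a finite module $N$, the module $\Phi^j(N)=\Ext^j(x^*\LL_{Y/\Z_p},\A_R\otimes_RN)$ lies in $\Coh^{\varphi,\gamma}(R)$, and vanishes for $j<-1$.

We claim that $\Phi^j(N)$ is continuous. Let $\fp$ be a prime with residue field $\kappa$. By flatness, $\Phi^j(R/\fp)_\kappa$ is the dual of $H_j(x_\kappa^*\LL_{Y/\Z_p})$. The image of $x_\kappa$ is one point. So by generic flatness $x_\kappa$ factors through a reduced locally closed substack $Y'$ on which the sheaves $H_i(\LL_{Y/\Z_p}|_{Y'})$ are vector bundles for $i\le j$. Then $H_j(x_\kappa^*\LL_{Y/\Z_p})$ is the pullback of a coherent sheaf on $Y'$. This sheaf extends to $Y$, so its pullback is continuous. The claim follows from Lemma \ref{cont}(3).

By Proposition \ref{herr}, $\mathbb T$ therefore maps $D^b_{\rm coh}(R)$ to $D^+_{\rm coh}(R)$. Let $\omega$ be a dualising complex of $R$ and $\mathbb D=\RHom_R(-,\omega)$. As $\A_R$ is flat over $R$, we have $\A_R\otimes_RN=\RHom_R(\mathbb DN,\A_R\otimes_R\omega)$. Hence
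\[
\mathbb T(N)=\RHom_R(\mathbb DN,\mathbb T(\omega))=\RHom_R(\mathbb D\mathbb T(\omega),N),
\]
and we take $\LL_x=\mathbb D\mathbb T(\omega)$.
\end{proof}

\begin{thm}\label{main}
Let $Y$ be an algebraic stack of finite presentation over $\Z_p$ such that $Y_{\F_p}$ has affine stabilisers. Then $\X_Y$ is a limit preserving Noetherian formal algebraic stack, and $\X_{Y,\red}$ is of finite presentation over $\F_p$.
\end{thm}
\begin{proof}
By Propositions \ref{prop-a}, \ref{prop-c}, \ref{prop-d} and \ref{prop-b}, Proposition \ref{criterion} applies. It remains to prove quasi-compactness and quasi-separatedness. Choose equivariant immersions of the $Q_i$ into finite-dimensional representations $W_i$ of $\GL_{n_i,\F_p}$.

An object of $\X_{Y_i}$ is an object of $\X_{n_i}$ over $\F_p$, together with a $(\varphi,\Gamma)$-invariant vector in the module attached to $W_i$ which lands in $[Q_i/\GL_{n_i}]$. Take a smooth cover of $\X_{n_i,\red}$ by an affine scheme of finite type. By Theorem \ref{EG}, the invariant vectors over this cover form an affine scheme of finite type. By Lemma \ref{basic}(1), those landing in $[Q_i/\GL_{n_i}]$ form a locally closed subscheme $P_i$. By Lemma \ref{basic}(2), every $\overline\F_p$-point of $\X_Y$ lifts to $\coprod P_i$. The image of $\coprod P_i$ is contained in that of finitely many charts, so these charts cover $\X_Y$.

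Let $x,x'\in\X_Y(R)$ with $R$ of finite type. By Lemma \ref{basic}(1), we can partition $\Spec R$ into finitely many reduced affine locally closed subschemes, over each of which both $x$ and $x'$ factor through strata. Over such a piece, $\Isom(x,x')$ is empty if the strata differ. Otherwise it is the closed subscheme of an $\Isom$ scheme of $\X_{n_i}$ where the two invariant vectors correspond. So it is affine of finite type. An algebraic space over $R$ which is quasi-compact and quasi-separated over each piece of such a partition is itself quasi-compact and quasi-separated. This finishes the proof.
\end{proof}

\subsection{The case of non-affine stabilisers}
Let $\cA$ be an elliptic curve over a smooth affine $\Z_p$-curve $C$. Suppose that $C_{\F_p}$ is irreducible and carries both ordinary and supersingular fibres. An example is the universal curve over $Y_1(N)$, with $N\geq5$ prime to $p$. Then $Y=B_C\cA$ is smooth and of finite presentation over $\Z_p$.

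For an $R$-point $P$ of $\cA$, let $x_P\in\W_Y(R)$ be the trivial torsor with trivial $\varphi$-structure, on which $\gamma$ acts through translation by $P$. We call these the \emph{constant objects}. Since $R$ is discrete, the map $\gamma^n\mapsto nP$ extends continuously to $\Gamma$ exactly when $P$ is killed by a power of $p$.

\begin{thm}\label{counter}
Let $\X\subset\W_Y$ be a strictly full subfunctor such that $x_P\in\X(R)$ if and only if $P$ is killed by a power of $p$. Then $\X$ is not a formal algebraic stack.
\end{thm}
\begin{proof}
Suppose that it is. Let $c$ be a supersingular point with residue field $\kappa$. Let $O=\kappa[[s,z]]$ be the completed local ring of $\cA_{\F_p}$ at the origin of $\cA_c$, where $s$ is a parameter at $c$. Let $P$ be the tautological $O$-point. It is $p$-power torsion over each Artinian quotient of $O$, so $x_P$ defines a map $\Spf O\to\X$. The preimage of $\X_\red$ is cut out by an ideal $I\subset O$.

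The finite flat group $\cA[p^n]$ over $\kappa[[s]]$ is a local scheme, so it is a closed subscheme of $\Spec O$. Its generic fibre is ordinary. Hence there is a height one prime $\fp_n$ such that $P$ has exact order $p^n$ over $O/\fp_n$. This ring is reduced, so $I\subset\fp_n$. The $\fp_n$ are distinct, so $I=0$.

Put $S=O/s=\kappa[[z]]$ and $S_k=S/z^k$. As $\X_\red$ is algebraic, some $x\in\X(S)$ has the same completion as $x_P$. We will show that $x\cong x_P$. This is a contradiction, since $P$ has infinite order over $S$.

The map $\Spec\A_S\to C$ underlying $x$ is $c$ modulo every $z^k$, so it equals $c$. The difference $x'=x-x_P$ is thus an equivariant $\cA_c$-torsor over $\A_S$, with compatible invariant sections $e_k$ over the $\A_{S_k}$. Torsors under abelian schemes over regular Noetherian schemes are torsion \cite[XIII]{Ray70}. So the torsor underlying some multiple $Nx'$ is trivial. In a trivialisation, $\varphi$ acts by $u\mapsto\varphi(u)+b$ with $b\in\cA_c(\A_S)$. As $\A_S^+$ is regular, $\cA_c(\A_S)=\cA_c(\A_S^+)$ by \cite[\S8.4, Corollary 6]{BLR90}.

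The group $\cA_c(\A_{S_k})/\cA_c(\A^+_{S_k})$ vanishes for $k=1$. In general it is an iterated extension of copies of $\A_\kappa/\A_\kappa^+$, so $\varphi-1$ is injective on it. The points $u_k=Ne_k$ satisfy $u_k-\varphi(u_k)=b$, and therefore lie in $\cA_c(\A^+_{S_k})$. Their limit $u\in\cA_c(\A_S^+)$ is an invariant section of $Nx'$.

The preimage of $u$ in $x'$ is the spectrum of an algebra $M\in\Coh^{\varphi,\gamma}(S)$. The $e_k$ give an equivariant homomorphism $\widehat M\to\widehat\A_S$. By Lemma \ref{modules} it comes from a map $M\to\A_S$, which is again a $\gamma$-equivariant ring homomorphism. So $x'$ is trivial.
\end{proof}

\section{Derived Emerton--Gee stack for general targets}
Let $Y$ again be as in Theorem \ref{main}, and put $d=[K:\Q_p]$. Following \cite{Min23,Min24}, we say that $\fX_Y$ is \emph{classical up to nilcompletion} if, on truncated animated rings, it is the \'etale sheafification of the left Kan extension of $\X_Y$.

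\begin{lem}\label{dimension}
Suppose that $\fX_Y$ is classical up to nilcompletion. Let $x\in\X_Y(\kappa)$ with $\kappa$ finite, and suppose that $\LL_x$ is perfect, with Euler characteristic $\chi$. If $S$ is a versal ring at $x$ of relative dimension $r$ over $\X_Y$, then $\dim S=1+r+\chi$.
\end{lem}
\begin{proof}
The number $\dim S-r$ does not depend on the versal ring, as one sees from the fibre product of two of them. So we may take $S=\widehat B_\fn$, where $\Spf B\to\X_Y$ is a smooth atlas and $B/\fn=\kappa$. Take $J$ to be radical. The schemes $\Spec B/J^n$ descend to closed algebraic substacks $\mathcal Z_n$ with colimit $\X_Y$.

The sheafified left Kan extension commutes with this filtered colimit on truncated rings, and it sends $\mathcal Z_n$ to the associated derived Artin stack. So $\LL_x^\vee$ is the colimit of the tangent complexes of the $\mathcal Z_n$ at $x$. By \cite[Theorem 6.15]{Qui70}, $\varinjlim_n\RHom(\LL_{(B/J^n)/B},\kappa)=0$. We obtain a triangle
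\[
\kappa^r\to\RHom(\LL_{S/\Z_p},\kappa)\to\LL_x^\vee .
\]

Write $S=P/\fa$ with $P=W(\kappa)[[t_1,\dots,t_n]]$. The triangle shows that $\LL_{S/P}$ is perfect. By Avramov's theorem \cite[Theorem 1.3]{Avr99}, a map of Noetherian rings of finite flat dimension whose cotangent complex has finite flat dimension is a local complete intersection. So $\fa$ is generated by a regular sequence, say of length $c$. Then $\dim S=1+n-c$, and the triangle gives $n-c=r+\chi$.
\end{proof}

\begin{thm}\label{classical}
Suppose that $d\ge2$ and that $Y$ is a flat local complete intersection over $\Z_p$. If $\fX_Y$ is classical up to nilcompletion, then $|Y_{\F_p}|$ is finite and discrete.
\end{thm}
\begin{proof}
Let $U\to Y$ be a smooth map from a scheme, of relative dimension $r$. Let $u$ be a closed point of $U_{\F_p}$, with residue field $\kappa$ and image $y\in Y(\kappa)$. Let $G$ be the stabiliser of $y$, and put $g=\dim G$ and $e=\dim_uU_{\F_p}$.

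Let $x\in\X_Y(\kappa)$ be the constant map $y$ with trivial $(\varphi,\Gamma)$-structure. By \eqref{tangent} and \cite{Her98},
\[
\LL_x^\vee=R\Gamma(G_K,\kappa)\otimes_\kappa(y^*\LL_{Y/\Z_p})^\vee.
\]
This complex is perfect, and Tate's Euler characteristic formula gives $\chi=-d(e-r)$.

By \eqref{tannaka} and Fontaine's equivalence, an object of $\X_Y$ over a finite ring $R$ is a pair $(y',\rho)$, with $y'\in Y(R)$ and $\rho:G_K\to\Aut(y')$ continuous. Deformations of $x$ together with a lift of $y'$ to $(U,u)$ are pro-represented by a complete local $\widehat\OO_{U,u}$-algebra $S$, by Schlessinger's criterion. This ring is versal of relative dimension $r$. So Lemma \ref{dimension} gives
\[
\dim S=1+r-d(e-r).
\]

We now bound $\dim S$ from below. The space $P=U\times_Y\Spec\kappa$ is smooth of dimension $r$ over $\kappa$, and its fibre over $u$ is $G$. Let $\widehat\OO_P$ be its completed local ring at the identity of this fibre. Over $P$ the stabiliser is the constant group $G$. Hence
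\[
S\,\widehat\otimes_{\widehat\OO_{U,u}}\widehat\OO_P\cong\widehat\OO_P\,\widehat\otimes_\kappa R^\square_G,
\]
where $R_G^\square$ is the framed deformation ring over $\kappa$ of the trivial representation. The left side has dimension at most $\dim S+g$. Obstruction theory for the smooth group $G_\red$, together with Tate's formula, gives $\dim R_G^\square\ge\dim R^\square_{G_\red}\ge(d+1)g$. Therefore $\dim S\ge r+dg$.

Comparing the two results gives $d(e-r+g)\le1$, and so $e\le r-g$. The preimage of the point $y$ in $U_{\F_p}$ is the image of $P$. It is locally closed of pure dimension $r-g$ and contains $u$. So it contains a generic point of $U_{\F_p}$, and $y$ is a generic point of $|Y_{\F_p}|$. Thus every closed point of the Noetherian space $|Y_{\F_p}|$ is generic, which proves the theorem.
\end{proof}

\end{document}
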